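\documentclass[11pt, oneside]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bs}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title[Correlation length of the Heisenberg chain]{The correlation length of the quantum Heisenberg ferromagnetic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Heisenberg ferromagnet, interchange process, regeneration, cycle structure}

\begin{document}
\begin{abstract}
Consider the spin-$S$ quantum Heisenberg ferromagnet on $\mathbf Z$ with coupling $J$ and temperature $T$. We prove that as $T\to0$, its correlation length is asymptotic to $JS^2/T$ and its susceptibility is asymptotic to $2JS^4/(3T^2)$. This confirms, for every $S$, predictions made in the 1980s. The result comes from an estimate, uniform over all large distances, for the probability that two sites share a cycle in the one-dimensional interchange process with any cycle weight $\theta>0$. The proof uses a loose analogue of the simultaneous regeneration that He \cite{He} used for cycles of Mallows permutations.
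\end{abstract}
\maketitle

\section{Introduction}
This paper determines how far spin correlations extend in the quantum Heisenberg ferromagnet on $\mathbf Z$ at low temperature. For the classical chain, whose spins are vectors of length $S$, Fisher \cite{Fi} computed the correlations exactly. As $T\to0$, the correlation length is asymptotic to $JS^2/T$ and the susceptibility to $2JS^4/(3T^2)$.

The same two formulas have long been expected for the quantum chain. They are supported by Takahashi's modified spin wave theory \cite{Ta}, by renormalization and scaling arguments \cite{Ko,TNS}, and for $S=1/2$ by numerical solutions of the Bethe ansatz equations \cite{TY,Ya}. To our knowledge neither formula has been proved for any $S$, even up to a constant factor.

We prove both. By T\'oth's representation \cite{To}, spin correlations are governed by the cycles of a random permutation that is biased towards having many cycles. We show that these cycles regenerate, in a suitable sense, on a scale much shorter than their extent. This lets us compute the rate at which they end.

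\subsection{Main results}
Fix $S\in\{\frac12,1,\frac32,\dotsc\}$, and let $\bS_x=(S_x^1,S_x^2,S_x^3)$ be the spin-$S$ operators at $x\in\mathbf Z$. The Hamiltonian on an interval is $-J\sum_x\bS_x\cdot\bS_{x+1}$, with $J>0$. By a theorem of Araki \cite{Ar}, the Gibbs states at temperature $T>0$ converge to a translation invariant state $\langle\cdot\rangle$ as the two ends of the interval go to infinity. The \emph{susceptibility} is
\[
\chi=\frac1T\sum_{x\in\mathbf Z}\langle S^3_0S^3_x\rangle=\frac1{3T}\sum_{x\in\mathbf Z}\langle\bS_0\cdot\bS_x\rangle .
\]
The \emph{correlation length} is the limit of $-x/\log\langle\bS_0\cdot\bS_x\rangle$ as $x\to\infty$. Either the upper or the lower limit may be used below.

\begin{theorem}\label{thm:spin}
Let $\xi=JS^2/T$. As $\xi\to\infty$, uniformly in $x\neq0$,
\[
\langle\bS_0\cdot\bS_x\rangle=S^2\exp\left(-\frac{|x|}{\xi}+O\left(\xi^{-1/30}\Big(1+\frac{|x|}{\xi}\Big)\right)\right).
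\]
Consequently, the correlation length is $\xi\,(1+O(\xi^{-1/30}))$, and
\[
\chi=\frac{2JS^4}{3T^2}\big(1+O(\xi^{-1/30})\big).
\]
The implied constants depend only on $S$.
\end{theorem}

We deduce this from a statement about permutations. Let $\Lambda\subset\mathbf Z$ be a finite interval, and give the edge $\{x,x+1\}$ a conductance $g_x$. We assume, for some integer $d\geq1$, that
\begin{equation}\label{eq:cond}
\text{all $g_x\geq1$, and among any $d$ consecutive edges one has $g_x\leq d$.}
\end{equation}
Write $\rho(a,b)=\sum_{a\leq x<b}1/g_x$ for the resistance between $a$ and $b$. The \emph{interchange process} applies the transposition $(x,x+1)$ at rate $g_x$. Run it for time $\beta$, and let $\P$ be its law reweighted by $\theta^{\#\text{cycles}}$ of the resulting permutation. We write $u\leftrightarrow v$ if $u$ and $v$ lie in the same cycle.

\begin{theorem}\label{thm:cycle}
Fix $\theta>0$ and $d\geq1$, assume \eqref{eq:cond}, and let $\beta\geq\beta_0(\theta,d)$. If $u,v\in\Lambda$ are at distance at least $\beta$ from the ends of $\Lambda$, and $v-u\geq\beta^{2/3}$, then
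\[
\P(u\leftrightarrow v)=\frac{1+O(\beta^{-1/3})}{1+\theta}\exp\left(-\frac{\theta\rho(u,v)}{\beta}\big(1+O(\beta^{-1/30})\big)\right).
\]
If all $g_x=1$ and $\Lambda=[-n,n]$ with $n\geq\beta^2$, then the cycle containing $0$ has expected length
\[
\frac{2\beta}{\theta(1+\theta)}\big(1+O(\beta^{-1/30})\big).
\]
The implied constants depend only on $\theta$ and $d$.
\end{theorem}

\begin{remark}
The spin-$1/2$ chain is the case $\theta=2$. Condition \eqref{eq:cond} allows arbitrarily large conductances, which we use to bind $2S$ such spins into one spin $S$. We have not optimized the exponent $1/30$. The corrections predicted in \cite{Ta} have relative order $T^{1/2}$.
\end{remark}

One feature of the proof has a parallel in He's treatment of Mallows permutations with $q>1$ \cite{He}. There, a cycle uses both halves of a two-sided process, and so the process is cut where the two halves regenerate simultaneously. Here, a cycle passes through an interval in both directions, and we look for intervals in which the two directions regenerate simultaneously.

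The meaning of regeneration is different here, and no theorem of \cite{He} applies directly. Edges that never ring are exact regeneration points, but they are far too rare. We use instead intervals of length $L\approx\beta^{2/3}$ in which every crossing trajectory meets itself. In such an interval, any two crossings in the same direction can be rewired. Thus the way in which the left side is connected to the right side is refreshed. When all $g_x=1$ there are about $\beta/L$ crossings in each direction. Counting rewirings then shows that a cycle which has come this far ends within the next $L$ sites with probability about $\theta L/\beta$.

The main difficulty is that the cycle weight is not local, while the estimates must survive conditioning on the very unlikely event that a cycle has travelled a long way. We therefore prove them conditionally on everything outside a somewhat larger interval.

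\subsection{Background}
Exponential decay of correlations at each $T>0$ is due to Araki \cite{Ar}. The method of complex rotations \cite{MS,KT} bounds the correlation length above by a constant times $1/T$. Napi\'orkowski and Seiringer \cite{NS} proved the spin wave asymptotics for the free energy of the chain, which is of order $T^{3/2}$. As in \cite{CGS}, such an estimate shows that nearby spins are aligned, but only up to distances of order $T^{-3/4}$.

For $\theta=1$, Gladkich and Peled \cite{GP} report work in preparation by Kozma and Sidoravicius showing that the expected cycle length has order $\min(\beta+1,|\Lambda|)$. Results of the same kind are known for Mallows permutations \cite{GP} and their $L^1$ version \cite{Zh}, and exponential localization for related models was proved in \cite{DH}. Regeneration was applied to Mallows permutations in \cite{BB}, and to their cycles in \cite{He,HMV}.

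Several of our tools are borrowed. The rewiring is Fomin's exchange of tails along a loop-erased path \cite{Fo}, and our insertion of loops is modelled on Wilson's algorithm \cite{Wi}. The trace estimates use complex rotations, the comparison method of Diaconis and Saloff-Coste \cite{DS}, and the rotational symmetry behind the current fluctuations of the open exclusion process found in \cite{DDR}. The factor $1/(1+\theta)$ is familiar from the split--merge picture of long cycles \cite{GUW}.

\subsection{Organization}
Section \ref{sec:loops} sets up the loop process and defines regenerating windows. Section \ref{sec:moments} bounds exponential moments of the numbers of loops and crossings, and compares $\P$ with the unweighted measure. Section \ref{sec:regen} shows that windows regenerate with very high probability. Theorems \ref{thm:spin} and \ref{thm:cycle} are proved in Section \ref{sec:main}.

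\section{Loop process}\label{sec:loops}
From now on $\theta$ and $d$ are fixed and $\beta$ is large. Constants $c,C>0$ may depend on $\theta$ and $d$. By \eqref{eq:cond}, we have $c(b-a)\leq\rho(a,b)\leq b-a$ whenever $b-a\geq d$.

\subsection{Loops and crossings}
View time as the circle $\mathbf R/\beta\mathbf Z$. On each edge $\{x,x+1\}$, place a Poisson process of \emph{marks} with rate $2g_x$, and declare each mark \emph{active} with probability $1/2$. Call this law $\P_1$. A particle that moves forward in time and jumps across the active marks traces out a closed \emph{loop}. Loops correspond to cycles, and $u\leftrightarrow v$ means that $(u,0)$ and $(v,0)$ are on one loop. The \emph{weight} of a configuration is $\theta^{\#\text{loops}}$, and $\P$ is $\P_1$ reweighted accordingly.

The marks cut the circles $\{x\}\times\mathbf R/\beta\mathbf Z$ into \emph{segments}. Each mark has two incoming and two outgoing segments, so the loops pass it exactly twice in total, whether or not it is active. To \emph{flip} a mark is to change whether it is active. A flip changes the pairing of the incoming with the outgoing segments, so it merges two loops or splits one.

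A \emph{trail} is a sequence of distinct segments, each starting at the mark where the previous one ends. We say that it \emph{passes} these marks. A \emph{circuit} is a closed trail, and a \emph{strand} is a trail that is part of a loop.

A \emph{window} is an interval $[a,b]\subseteq\Lambda$, and its marks are those on the edges between $a$ and $b$. \emph{Inside} the window means strictly between $a$ and $b$. A \emph{rightward crossing} is a strand whose first segment is at $a$, whose last is at $b$, and whose other segments are inside. Leftward crossings are defined likewise. The two kinds alternate along each loop, so they are equally numerous. Let $N(a,b)$ be the number of rightward crossings, and $I(a,b)$ the number of loops inside the window. Both depend only on the marks of the window.

\begin{lemma}\label{lem:separate}
Let $\Gamma$ be a circuit inside $[a,b]$. Any trail between $a$ and $b$ that has no segment in common with $\Gamma$ passes a mark that $\Gamma$ passes.
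\end{lemma}
\begin{proof}
At all times $\Gamma$ occupies the same number $w\geq1$ of sites. Move along the trail, and count how many of these sites are currently to the left. The count goes from $0$ to $w$, or from $w$ to $0$. It can change only at a mark passed by both.
\end{proof}

We compare probabilities by the following double counting.

\begin{lemma}\label{lem:count}
Let $\P'$ be $\P$ conditioned on the marks outside some window. Suppose that to each configuration in an event $E$ we assign some configurations in $E'$, by flipping marks of the window, and that their weights add up to at least $k$ times its own weight. If no configuration is assigned more than $k'$ times, then $k\P'(E)\leq k'\P'(E')$.
\end{lemma}
\begin{proof}
Given the positions of the marks, there are finitely many configurations, and their probabilities are proportional to their weights. Sum over the assignments.
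\end{proof}

\subsection{Backbones}
Let $A$ be a crossing. Let $p_1$ be the first mark it passes, and let $p_{i+1}$ be the next mark it passes after its last passage through $p_i$. The first segment of $A$, followed by the segments along which $A$ last leaves $p_1,p_2,\dotsc$, is a trail across the window. We call this loop erasure the \emph{backbone} of $A$. The part of $A$ between the two backbone segments at $p_i$ is either empty or a circuit, and we call it the \emph{detour} at $p_i$.

\begin{lemma}\label{lem:insert}
Let $A$ be a crossing of a window, and let $\Gamma_1,\dotsc,\Gamma_k$ be distinct loops inside it. For each $j$, flip the first backbone mark of $A$ that $\Gamma_j$ passes. Then these loops are absorbed into $A$, and the other crossings are unchanged. The new crossing has the same backbone, and $\Gamma_j$ is its detour at the corresponding flipped mark.
\end{lemma}
\begin{proof}
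The mark for $\Gamma_j$ exists by Lemma \ref{lem:separate}. It is passed once by $A$, once by $\Gamma_j$, and by nothing else. After the flips, the crossing goes once round $\Gamma_j$ on reaching this mark, and then continues as before. Since $\Gamma_j$ passes no earlier backbone mark, the crossing last leaves each backbone mark along the same segment as before.
\end{proof}

\subsection{Regenerating windows}
We say that a window \emph{regenerates} if every rightward crossing and every leftward crossing passes some mark twice.

\begin{lemma}\label{lem:switch}
To any two crossings of a regenerating window in the same direction, one can associate a mark that each of them passes once. Flipping it gives two crossings with their final parts exchanged, and the mark can be recovered from these two new crossings.
\end{lemma}
\begin{proof}
Let $A$ be the crossing whose first mark is earlier in $[0,\beta)$, and let $A'$ be the other. As $A'$ passes a mark twice, it contains a circuit inside the window. By Lemma \ref{lem:separate}, it passes a backbone mark of $A$. We choose the first such mark $p_k$.

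After the flip, the first crossing follows $A$ up to $p_k$ and $A'$ afterwards. The marks $p_1,\dotsc,p_{k-1}$ are passed neither by $A'$ nor by the part of $A$ after $p_k$. Hence the new backbone again begins with $p_1,\dotsc,p_k$, and $p_k$ is the first of these that the second new crossing passes.
\end{proof}

Remove from the loops the parts of the crossings that lie inside the window. A loop that contains crossings falls into pieces of two alternating kinds. A \emph{top} leads from a rightward crossing to the next leftward crossing, and a \emph{bottom} leads from a leftward crossing to the next rightward crossing. For the window $[a,b]$ there are $N(a,b)$ tops. Segments of such a loop at sites $\geq b$ lie in tops, and those at sites $\leq a$ lie in bottoms.

If the window regenerates, Lemma \ref{lem:switch} gives three operations on any two tops $e\neq e'$.
\begin{itemize}
\item The \emph{rightward switch} exchanges the bottoms that precede $e$ and $e'$.
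\item The \emph{leftward switch} exchanges the bottoms that follow $e$ and $e'$.
\item The \emph{double switch} does both. This makes sense because a switch in one direction leaves the crossings in the other direction unchanged.
\end{itemize}
If $e$ and $e'$ are on one loop, a single switch separates them and multiplies the weight by $\theta$. Otherwise it joins their loops and divides the weight by $\theta$. The double switch makes $e$ and $e'$ trade places, so it preserves the weight. No switch alters the tops and bottoms themselves. In each case the old configuration is determined by the new one and the pair $\{e,e'\}$.

\section{Moment estimates for loops and crossings}\label{sec:moments}
We begin with $\P_1$. Attach a copy of $\mathbf C^m$ to each site of an interval, let $\tau_{x,y}$ exchange two tensor factors, and put $H=\sum_xg_x(1-\tau_{x,x+1})$. Expanding the exponential over the active marks shows that $\Tr e^{-tH}$ is the expectation of $m^{\#\text{cycles}}$ for the interchange process on that interval at time $t$ \cite{To}.

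The transposition $(x,y)$ is a product of fewer than $2(y-x)$ adjacent ones, each used at most twice. Since $(f,(1-\tau)f)=\frac12\|f-\tau f\|^2$, the triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:path}
1-\tau_{x,y}\leq4(y-x)\sum_{x\leq i<y}(1-\tau_{i,i+1}).
\end{equation}
The next bound is of a standard type, compare \cite{CGS,NS}.

\begin{lemma}\label{lem:trace}
For an interval of $n$ sites and $t\geq2$, we have
\[
\log\Tr e^{-tH}\leq C_m(1+n/\sqrt t)\log^2t .
\]
\end{lemma}
\begin{proof}
Dropping terms from $H$ increases the trace. So cut the interval into at most $1+Cn\sqrt{(\log t)/t}$ blocks, whose sizes $k$ satisfy $4k^2\log k\leq t$.

On one block, decompose $(\mathbf C^m)^{\otimes k}$ into isotypic components for the symmetric group. They are indexed by partitions $\lambda$ of $k$ with at most $m$ rows, and the component $\lambda$ has dimension at most $(k+1)^{m^2}k^{k-\lambda_1}$. On it, $\sum_{x<y}\tau_{x,y}$ acts as the sum of the contents of $\lambda$, which is at most $k(\lambda_1-1)/2$. Hence by \eqref{eq:path},
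\[
H\geq\frac1{2k^3}\sum_{x<y}(1-\tau_{x,y})\geq\frac{k-\lambda_1}{4k^2}
\]
on this component. The trace for the block is therefore at most $(k+1)^{m^2+m}$.
\end{proof}

The following is a form of Ohm's law for the number of crossings.

\begin{lemma}\label{lem:ohm}
Fix $s_0$. If $b-a\geq\sqrt\beta$ and $\beta^{-1/4}\leq|s|\leq s_0$, then
\[
\log\E_1e^{sN(a,b)}\leq\frac{\beta}{\rho(a,b)}(s+Cs^2)+C\,\frac{b-a}{|s|\sqrt\beta}\log^2\beta,
\]
where $C$ may depend on $s_0$.
\end{lemma}
\begin{proof}
Write $N$, $I$ and $\rho$ for the quantities attached to $[a,b]$. Let $\Phi(t)=\E_1(2^Ie^{sN})$, computed with a time circle of length $t$. We describe $\Phi$ in two ways.

First, start from a state $\eta\in\{0,1\}^{\{a+1,\dotsc,b-1\}}$, and let the active marks exchange values for time $t$, with $\eta(a)=1$ and $\eta(b)=0$ held fixed. Let $K$ be the sum of $(\eta(x)-\eta(x+1))/g_x$ over the active marks, where $\{x,x+1\}$ is the edge of the mark and $\eta$ is taken just before it. The final state equals the initial one precisely when strands entering from $a$ carry $1$, strands entering from $b$ carry $0$, and each loop inside carries a constant value. This happens for $2^I$ initial states, and for each of them $K=\rho N$. In every state, $e^h\leq1+h+h^2$ for $|h|\leq 1$ gives
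\[
\sum_{a\leq x<b}g_x\left(\exp\Big(\frac{s(\eta(x)-\eta(x+1))}{\rho g_x}\Big)-1\right)\leq\frac{s+s^2}{\rho},
\]
because the linear terms telescope. So $e^{sK/\rho}$ has mean at most $e^{t(s+s^2)/\rho}$ from any initial state. Summing over the initial states,
\begin{equation}\label{eq:growth}
\Phi(t)\leq2^{b-a}e^{t(s+s^2)/\rho}\qquad\text{for all }t>0.
\end{equation}

Second, attach $\mathbf C^2$ to each site inside the window, and let $H$ be as above for these sites. If $s<0$, choose real unit vectors $\phi,\phi'$ with $(\phi,\phi')^2=e^s$, and put $\alpha=0$. If $s>0$, take $\phi=\phi'=(1,1)/\sqrt2$, and choose $\alpha$ with $\cosh^2\alpha=e^s$. Let $P$ project the factor at $a+1$ onto $\phi$, and let $P'$ project the factor at $b-1$ onto $\phi'$. With $\sigma=\mathrm{diag}(1,-1)$ and $\alpha_x=\alpha/(g_x\,\rho(a+1,b-1))$, define
\[
M=g_a(P-1)+g_{b-1}(P'-1)+\sum_{a<x<b-1}g_x\big(e^{\alpha_x(\sigma_{x+1}-\sigma_x)}\tau_{x,x+1}-1\big).
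\]
Expand $\Tr e^{tM}$ over the active marks and contract along strands. A loop inside contributes $2$, and a strand that returns to the side it came from contributes $1$. A rightward crossing contributes $(\phi',e^{\alpha\sigma}\phi)$, and a leftward one contributes $(\phi,e^{-\alpha\sigma}\phi')$. The product of these last two numbers is $e^s$. Thus $\Phi(t)=\Tr e^{tM}$.

Let $\mu_j$ be the eigenvalues of $M$. The Laplace transform of $\Phi$ has a pole at each of them, so \eqref{eq:growth} implies $\re\mu_j\leq(s+s^2)/\rho$. The Hermitian part of $e^{\alpha_x(\sigma_{x+1}-\sigma_x)}\tau_{x,x+1}$ is $\cosh(\alpha_x(\sigma_{x+1}-\sigma_x))\tau_{x,x+1}$, and so
\[
\tfrac12(M+M^*)\leq-H+\sum_xg_x(\cosh2\alpha_x-1)\leq-H+C/\rho .
\]
In an orthonormal basis that makes $M$ triangular, the diagonal entries of $\frac12(M+M^*)$ are the $\re\mu_j$. Jensen's inequality then gives $\sum_je^{t\re\mu_j}\leq e^{Ct/\rho}\Tr e^{-tH}$. Therefore, for $0<t\leq\beta$,
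\[
\E_1e^{sN}\leq\Phi(\beta)\leq e^{(\beta-t)(s+s^2)/\rho}\,e^{Ct/\rho}\Tr e^{-tH}.
\]
Take $t=\min(1,s^2)\beta$ and apply Lemma \ref{lem:trace}.
\end{proof}

We now pass to the weighted measure. Put $B=\lceil\beta^{3/4}\rceil$ and $R=\lceil\beta^{4/5}\rceil$. Fix a \emph{centre} $y$ with $[y-R,y+R]\subseteq\Lambda$, and let $\P^*$ be $\P$ conditioned on all the marks outside this window. Every estimate for $\P^*$ below is uniform in the centre and in the conditioning. Let
\[
V_j=[y-(j+1)B,\ y+(j+1)B].
\]

\begin{proposition}\label{prop:compare}
If an event $E$ depends only on the marks of $V_0$, then
\[
\P^*(E)\leq\exp(C\beta^{1/4}\log^2\beta)\,\P_1(E)^{1/2}.
\]
\end{proposition}
\begin{proof}
Put $\Theta=\max(2,\theta,1/\theta)$ and $r=\lceil\log_2\beta\rceil$. For $j\leq r$, let $Y_j$ be the number of loops that visit $V_j$, and let $h_j=\log\E^*\Theta^{Y_j}$. The loops avoiding $V_j$ do not depend on the marks of $V_j$. So any function $f\geq0$ of these marks satisfies $\E^*(\theta^{-Y_j}f^2)=\E^*(\theta^{-Y_j})\,\E_1f^2$. By Cauchy--Schwarz,
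\begin{equation}\label{eq:cs}
(\E^*f)^2\leq\E^*(\theta^{Y_j})\,\E^*(\theta^{-Y_j})\,\E_1f^2\leq e^{h_j}\,\E_1f^2 .
\end{equation}
It remains to bound $h_0$.

A loop that visits $V_j$ either lies inside $V_{j+1}$ or crosses one of the two windows of length $B$ flanking $V_j$. Hence $Y_j\leq G$, where $G$ is the sum of $I$ for $V_{j+1}$ and of $N$ for the two flanking windows. Apply Lemma \ref{lem:trace} with $m=\lceil\Theta^6\rceil$ to the first term, and Lemma \ref{lem:ohm} with $s=6\log\Theta$ to the others. H\"older's inequality gives $\log\E_1\Theta^{2G}\leq C(j+1)\beta^{1/4}\log^2\beta$. Since $G$ depends only on the marks of $V_{j+1}$, we may take $f=\Theta^G$ in \eqref{eq:cs} with index $j+1$. Thus
\begin{equation}\label{eq:contract}
h_j\leq\tfrac12h_{j+1}+C(j+1)\beta^{1/4}\log^2\beta\qquad(j<r).
\end{equation}

For $h_r$ a crude bound suffices. Enlarge $V_r$ by at most $d$ sites on each side, so that the two edges leaving it have conductance at most $d$. Let $Z$ be the number of marks on these two edges. Then $Y_r\leq\beta+Z$. Adding a mark changes the number of loops by at most one, so conditioning on all other edges gives $\E^*\Theta^Z\leq\E_1\Theta^{2Z}/\E_1\Theta^{-Z}\leq e^{C\beta}$. Hence $h_r\leq C\beta$, and iterating \eqref{eq:contract} gives $h_0\leq C\beta^{1/4}\log^2\beta$.
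\end{proof}

\section{Regeneration estimates}\label{sec:regen}
We use the parameters
\[
\ell=\lceil\beta^{16/25}\rceil,\qquad L=\lceil\beta^{2/3}\rceil,\qquad\delta=\beta^{-1/30},\qquad\eps=\exp(-\beta^{1/50}).
\]
Whenever $\P^*$ is used, all windows are understood to lie in $V_0$. Call $[a,b]$ \emph{regular} if $|N(a,b)\rho(a,b)/\beta-1|\leq\delta$. Call it \emph{calm} if no piece of a loop stays inside it, lasts for time at most $\beta$, and has its endpoints at least $\ell/2$ sites apart.

\begin{lemma}\label{lem:regular}
Outside an event of $\P^*$-probability at most $\exp(-c\beta^{4/15})$, all windows of length between $\ell$ and $2L$ are regular, and all windows of length $3\ell$ are calm.
\end{lemma}
\begin{proof}
There are at most $C\beta^2$ windows, and $4/15>1/4$. By Proposition \ref{prop:compare}, it suffices to prove the bound for one window under $\P_1$.

Use Lemma \ref{lem:ohm} with $s=\pm c\delta$, for a small constant $c$. By Markov's inequality, regularity fails with probability at most
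\[
2\exp\left(-c\,\delta^2\frac\beta L+C\frac{L}{\delta\sqrt\beta}\log^2\beta\right)\leq\exp(-c\beta^{4/15}),
\]
since the second term in the exponent is $O(\beta^{1/5}\log^2\beta)$.

Suppose that $[a,a+3\ell]$ is not calm, and cut the offending piece at time $0$. One of the resulting parts has endpoints at least $\ell/4$ apart. It lies on the trajectory of a particle of the interchange process on $[a-\ell,a+4\ell]$ during $[0,\beta]$. After first visiting $[a,a+3\ell]$, this particle must move at least $\ell/8$ sites. Until it does so, its displacement $D_t$ measured in resistance is a martingale, and $\exp(\lambda D_t-2\lambda^2t)$ is a supermartingale for $|\lambda|\leq1$. Summing over the particles bounds the probability by $C\ell\exp(-c\ell^2/\beta)$. Finally, $\ell^2/\beta\geq\beta^{7/25}\geq\beta^{4/15}$.
\end{proof}

Proposition \ref{prop:compare} loses too much to give regeneration directly, so we continue with flips. We first produce many small loops.

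\begin{lemma}\label{lem:small}
We have $\P^*\big(I(a,a+L)<cL/\ell\big)\leq Ce^{-cL/\ell}$.
\end{lemma}
\begin{proof}
Consider a window $[x,x+3\ell]$, and write $N_i=N(x,x+i\ell)$. Call it good if it is calm and $[x,x+i\ell]$ is regular for $i=1,2,3$. In that case $N_1\leq C\beta/\ell$ and $N_2-N_3\geq c\beta/\ell$. Let $E$ be the event that the window is good and has no loop inside. We claim that $\P'(E)\leq1-c$, where $\P'$ is $\P$ conditioned on the marks outside $[x,x+3\ell]$.

Suppose that $E$ holds. Starting from the last segment of a rightward crossing of $[x,x+\ell]$, follow the loop until it reaches $x$ or $x+3\ell$. Call this strand the continuation of the crossing. Exactly $N_2-N_3$ continuations visit $x+2\ell$ and end at $x$.

Each of these passes some mark twice. To see this, let $X(t)$ be its position after time $t$. There is a maximal time interval $[t_0,t_1)$ on which $X>x+\ell$ and which includes a visit to $x+2\ell$. Calmness gives $t_1-t_0>\beta$. So $X(t)<X(t+\beta)$ just before $t=t_0$, while $X(t)>X(t+\beta)$ just after $t=t_1-\beta$. These two positions belong to the same time on the circle and never coincide. They must therefore be exchanged at a mark.

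For such a continuation, flip the first mark $p$ along it that it passes twice. This detaches a loop $\Gamma$, now the only loop inside the window, and multiplies the weight by $\theta$. The rightward crossings of $[x,x+\ell]$ are unchanged. Once we know which of them was used, we recover $p$ as the first mark along its new continuation that $\Gamma$ passes. Lemma \ref{lem:count} gives
\[
\theta\,\frac{c\beta}{\ell}\,\P'(E)\leq\frac{C\beta}{\ell}\big(1-\P'(E)\big),
\]
which proves the claim.

Now place $\lfloor L/(3\ell)\rfloor$ such windows in $[a,a+L]$, with no edges in common. Each event $E$ depends only on the marks of its own window. By the claim, the number of windows in which $E$ fails dominates a binomial variable with success probability $c$. If all the windows are good, each failure supplies a loop. A Chernoff bound and Lemma \ref{lem:regular} complete the proof.
\end{proof}

\begin{proposition}\label{prop:regen}
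With $\P^*$-probability at least $1-\eps$, the window $[a,a+L]$ regenerates and both $[a,a+L]$ and $[a,a+2L]$ are regular.
\end{proposition}
\begin{proof}
Let $k=\lceil cL/\ell\rceil$, with $c$ from Lemma \ref{lem:small}. Let $E$ be the event that $[a,a+L]$ is regular, has at least $k$ loops inside, and does not regenerate. On $E$, choose $k$ of these loops, and a crossing $A$ that passes no mark twice. Insert any subset of the chosen loops into $A$ by Lemma \ref{lem:insert}. The resulting weights add up to $(1+1/\theta)^k$ times the original weight.

All detours of $A$ were empty. So the flipped marks are exactly the backbone marks at which the new crossing has a nonempty detour. The window has at most $\beta$ crossings, so each new configuration arises at most $\beta$ times. Hence $\P^*(E)\leq\beta(1+1/\theta)^{-k}$ by Lemma \ref{lem:count}. Since $L/\ell$ has order $\beta^{2/75}$ and $2/75>1/50$, the result follows from Lemmas \ref{lem:regular} and \ref{lem:small}.
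\end{proof}

\section{Proofs of main theorems}\label{sec:main}

\subsection{Passing one window}
Tops, bottoms and switches now refer to the window $[a,a+L]$. A top is \emph{high} if it visits $a+2L$, and \emph{low} otherwise. Put $\rho_1=\rho(a,a+L)$ and $\rho_2=\rho(a,a+2L)$. There are $N(a,a+2L)$ high tops. So on the event in Proposition \ref{prop:regen}, the numbers of high and low tops are
\begin{equation}\label{eq:tops}
\frac{\beta}{\rho_2}(1+O(\delta))\qquad\text{and}\qquad\Big(\frac\beta{\rho_1}-\frac\beta{\rho_2}\Big)(1+O(\delta)).
\end{equation}
Both have order $\beta/L$, and switches preserve both. We apply Lemma \ref{lem:count} only to configurations in that event, at the cost of an error $O(\eps)$.

Fix a point $o$ of space-time, at a site that is either at most $a$ or at least $a+L$. Let $F$ be the event that its loop visits both $a$ and $a+L$. On $F$ we define a top $e_o$ on this loop. In the first case $o$ lies in a bottom, and $e_o$ is the top that precedes this bottom. In the second case $e_o$ is the top containing $o$. All switches preserve $F$, and rightward switches preserve $e_o$.

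Let $E\subseteq F$ be the event that the loop of $o$ has no high top. Let $E'\subseteq F$ be the event that it has a high top but $e_o$ is low.

\begin{lemma}\label{lem:close}
We have $\P^*(E)=\dfrac{\theta\rho_2}{\beta}(1+O(\delta))\,\P^*(E')+O(\eps)$.
\end{lemma}
\begin{proof}
On $E$, apply the rightward switch to $e_o$ and any high top $e'$. This divides the weight by $\theta$. It gives a configuration in $E'$ in which $e'$ is the first high top after $e_o$, so each outcome arises at most once.

On $E'$, apply the rightward switch to $e_o$ and the first high top after it. This multiplies the weight by $\theta$ and gives a configuration in $E$. Each outcome arises at most once for each of its high tops. Lemma \ref{lem:count} and \eqref{eq:tops} give the two required inequalities.
\end{proof}

\begin{lemma}\label{lem:start}
The loop through a given point at site $x$ visits $x+L$ with $\P^*$-probability $1-O(L/\beta)$. The same holds for $x-L$.
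\end{lemma}
\begin{proof}
Call the point $o$, and take $a=x-L$. If the loop misses $x+L$, then either $E$ holds or the loop lies inside $[a,a+2L]$. The first event has probability $O(L/\beta)$ by Lemma \ref{lem:close}.

In the second case, use Lemma \ref{lem:insert} to insert the loop into any of the at least $c\beta/L$ rightward crossings of $[a,a+2L]$. This divides the weight by $\theta$. Afterwards $o$ lies in exactly one detour of one crossing, and this identifies the flipped mark. So the second event also has probability $O(L/\beta)$. The statement for $x-L$ follows by reflection.
\end{proof}

\begin{proposition}\label{prop:step}
Suppose that $o$ is at a site at most $a$, and that $z$ is a point at site $a+L$. Then
\begin{align}
\P^*(E)&=\frac{\theta(\rho_2-\rho_1)}{\beta}(1+O(\delta))\,\P^*(F)+O(\eps),\label{eq:hazard}\\
\P^*(o\text{ and }z\text{ are on one loop})&=\frac{\P^*(F)}{1+\theta}+O(L/\beta).\label{eq:same}
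\end{align}
\end{proposition}
\begin{proof}
On $F$, apply the double switch to $e_o$ and any top $e'$ of the opposite type, high or low. This is the step that needs both directions to regenerate at once. The weight is unchanged, and $e'$ becomes the new $e_o$. To undo the switch we need only know the old $e_o$. Applying Lemma \ref{lem:count} in both directions, the probabilities that $e_o$ is high and low are in the ratio of the numbers \eqref{eq:tops}, up to a factor $1+O(\delta)$ and an error $O(\eps)$. Therefore
\[
\P^*(E)+\P^*(E')=\Big(1-\frac{\rho_1}{\rho_2}\Big)(1+O(\delta))\,\P^*(F)+O(\eps).
\]
Together with Lemma \ref{lem:close} and $L/\beta\leq\delta$, this proves \eqref{eq:hazard}.

Let $F'\subseteq F$ be the event that the loop of $z$ also visits $a$. By Lemma \ref{lem:start}, $\P^*(F\setminus F')=O(L/\beta)$. If $o$ and $z$ are on one loop then $F'$ holds. On $F'$, the point $z$ lies in a top $e_z$.

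When $e_o=e_z$, apply the leftward switch to this top and any other top $e'$. The weight changes by a bounded factor and $e'$ becomes the new $e_o$, so each outcome arises at most once. Thus $\P^*(F',\,e_o=e_z)=O(L/\beta)$.

When $e_o\neq e_z$, apply the rightward switch to these two tops. It preserves both labels, and changes whether they are on one loop. Lemma \ref{lem:count} in both directions gives
\[
\P^*(F',\text{ different loops})=\theta\,\P^*(F',\text{ one loop},\ e_o\neq e_z)+O(\eps),
\]
and \eqref{eq:same} follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:spin} and \ref{thm:cycle}}
We first chain the windows together, and then return to spins.

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
Let $o=(u,0)$, and let $Q(x)$ be the $\P$-probability that the loop of $o$ visits $[x,\infty)$. For a centre $y$, the event that it visits $[y-R,\infty)$ is determined by the marks on which $\P^*$ is conditioned. So we may integrate Proposition \ref{prop:step} over this event.

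Put $q_k=Q(u+kL)$. We have $q_0=1$, and $q_1\geq1-CL/\beta$ by Lemma \ref{lem:start}. For $k\geq1$ with $a=u+(k-1)L\leq v$, take $y=a$ in \eqref{eq:hazard}. This gives
\begin{equation}\label{eq:rec}
q_k-q_{k+1}=\frac{\theta\rho(a+L,a+2L)}{\beta}(1+O(\delta))\,q_k+O(\eps)\,Q(a-R).
\end{equation}
Let $C_1=\max(C,2\theta)$, and suppose that $q_{j+1}\geq(1-C_1L/\beta)q_j$ for all $j<k$. As $R=o(\beta)$, this implies $Q(a-R)\leq2q_k$. The last term of \eqref{eq:rec} can then be absorbed into the first, so
\[
\log\frac{q_{k+1}}{q_k}=-\frac{\theta\rho(a+L,a+2L)}{\beta}(1+O(\delta)).
\]
In particular the supposition holds for $j=k$, and hence throughout by induction. Summing over $k$ and using the monotonicity of $Q$, we obtain
\begin{equation}\label{eq:Q}
Q(v)=(1+O(L/\beta))\exp\left(-\frac{\theta\rho(u,v)}{\beta}(1+O(\delta))\right).
\end{equation}
The bounds on $q_{j+1}/q_j$ also give $Q(v-R)\leq2Q(v)$.

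Now use \eqref{eq:same} with $y=v$, $a=v-L\geq u$ and $z=(v,0)$. After integrating,
\[
\P(u\leftrightarrow v)=\frac{Q(v)}{1+\theta}+O(L/\beta)\,Q(v-R)=\frac{1+O(L/\beta)}{1+\theta}\,Q(v),
\]
which is the first assertion.

For the second, sum $\P(0\leftrightarrow v)$ over $v$, using reflection symmetry. The sites with $|v|<L$ contribute $O(L)$. By \eqref{eq:Q}, the sites within distance $\beta$ of the ends contribute $O(\beta e^{-c\beta})$. The remaining sites contribute $\frac{2\beta}{\theta(1+\theta)}(1+O(\delta))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spin}]
Take $\theta=2$, $d=2S$ and $\beta=2\xi$. Let $\Lambda$ consist of $n$ consecutive blocks of $d$ sites. Give conductance $\kappa\geq1$ to the edges within blocks, and conductance $1$ to the edges between blocks. Then \eqref{eq:cond} holds for every $\kappa$. Put spin-$1/2$ operators $\bs_u$ at the sites, so that $\tau_{u,v}=2\,\bs_u\cdot\bs_v+\frac12$. Let $\langle\cdot\rangle_\kappa$ be the state with density proportional to $e^{-\beta H}$. T\'oth's representation \cite{To} states that
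\[
\langle\bs_u\cdot\bs_v\rangle_\kappa=\tfrac34\,\P(u\leftrightarrow v).
\]

Let $\Pi$ project onto the tensors that are symmetric within each block. Its range is the kernel of the part of $H$ multiplied by $\kappa$, so $e^{-\beta H}\to\Pi e^{-\beta\Pi H\Pi}$ as $\kappa\to\infty$. On this range the total spin $\bS_x$ of block $x$ is a spin $S$. For $u$ and $v$ in distinct blocks $x$ and $x'$, we have $\Pi\,\bs_u\cdot\bs_v\,\Pi=d^{-2}\,\bS_x\cdot\bS_{x'}\,\Pi$. Since $2\beta/d^2=J/T$, the limiting state is the Gibbs state of the spin-$S$ chain on $n$ sites.

Suppose that $dx\geq L$. Apply Theorem \ref{thm:cycle} with $v=u+dx$, and note that $\rho(u,v)\to x$ as $\kappa\to\infty$. Letting $\kappa\to\infty$ and then $\Lambda\uparrow\mathbf Z$ gives
\[
\langle\bS_0\cdot\bS_x\rangle=d^2\cdot\frac34\cdot\frac{1+O(\beta^{-1/3})}{3}\exp\Big(-\frac{2x}\beta(1+O(\delta))\Big).
\]
This is the required estimate, because $d^2/4=S^2$ and $\beta/2=\xi$.

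Suppose instead that $0<dx<L$. The function $t\mapsto\log\Tr e^{-tH}$ is convex and nonnegative, so Lemma \ref{lem:trace} gives, for large $n$,
\[
\langle H\rangle_\kappa\leq\frac2\beta\log\Tr e^{-\beta H/2}\leq Cn\beta^{-3/2}\log^2\beta .
\]
By \eqref{eq:path}, $\sum_u\langle1-\tau_{u,u+dx}\rangle_\kappa\leq4L^2\langle H\rangle_\kappa$. Divide by $n$ and take the same limits. By translation invariance,
\[
0\leq1-S^{-2}\langle\bS_0\cdot\bS_x\rangle\leq C\beta^{-1/6}\log^2\beta,
\]
which is again within the stated error.

Letting $x\to\infty$ gives the correlation length. Summing over $x$, with the bounded term $S(S+1)$ at $x=0$, gives $3T\chi=2\xi S^2(1+O(\delta))$.
\end{proof}

\end{document}
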